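\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{hyp}{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\cd}{\mathrm{cd}}
\newcommand{\qed}{\hfill$\square$\medskip}

\title{Repeated Minimum Distances in High Dimension and the Contact Dimension of Dense Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent This paper studies Erd\H{o}s's repeated minimum distance problem in dimensions so high that kissing number bounds say nothing. Among $d^k$ points of $\R^d$, the minimum distance is shown to occur for at most a fraction $\exp(-ck/\log k)$ of the pairs, uniformly in $d$. Reed--Solomon codes attain a fraction $\exp(-Ck\log k)$, so the extremal fraction is $\exp(-k^{1+o(1)})$ whenever $d\geq100k^2$. It follows that every graph with $n$ vertices and positive edge density has contact dimension $n^{\Omega(1)}$. The upper bound holds for the zero entries of any symmetric matrix of rank $d$ with a negative diagonal, nonnegative off-diagonal entries, and one positive eigenvalue. In particular, it covers packings of balls of arbitrary radii. An application limits the gadgets used in reductions to the closest pair problem.
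\end{abstract}

\section{Introduction}

Suppose $n$ points $x_1,\ldots,x_n\in\R^d$ have minimum distance one, and consider the matrix
\begin{equation}\label{eq:model}
M_{ij}=\norm{x_i-x_j}^2-1,\qquad i,j=1,\ldots,n.
\end{equation}
Its zero entries are the \emph{contacts}: the ordered pairs for which the balls of diameter one centered at $x_i$ and $x_j$ touch. How many contacts can there be? The question goes back to Erd\H{o}s (1946). In a fixed dimension the answer is of order $n$, because a ball touches at most $2^{O(d)}$ others.

This paper concerns the range in which $d$ is much larger than $\log n$, where that argument is vacuous. Write $n=d^k$, and let $p(n,d)$ be the largest possible number of contacts divided by $n^2$. For $k=1$, a regular simplex makes every pair a contact. The basic question is whether $p(n,d)$ must become small as $k$ grows, however large $d$ is, and at what rate.

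The same question can be asked about graphs. The \emph{contact dimension} $\cd(G)$ is the least $d$ such that $G$ is the minimum distance graph of a subset of $\R^d$. Can a graph with $n$ vertices and $\Omega(n^2)$ edges have contact dimension $n^{o(1)}$? Karthik and Manurangsi (2020) showed that $n^{2-\varepsilon}$ edges are possible in dimension $(\log n)^{O(1/\varepsilon)}$. In the other direction, polynomial lower bounds were known for particular graphs, such as complete bipartite and random graphs. To my knowledge, no bound larger than a power of $\log n$ was available for all dense graphs.

Two difficulties stand in the way. First, a dense graph need only contain balanced complete bipartite subgraphs of logarithmic size, and these fit in logarithmic dimension. Excluding one such subgraph therefore cannot give a polynomial bound. Second, the rank of \eqref{eq:model} is not an obstruction by itself. Half of all pairs can be at a common distance already in $\R^4$, if that distance is not required to be the smallest.

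The main result is that, for absolute constants $c,C>0$ and all large $k$,
\begin{equation}\label{eq:main}
\exp(-Ck\log k)\ \leq\ p(d^k,d)\ \leq\ \exp(-ck/\log k).
\end{equation}
The upper bound is new and holds for every $d\geq2$. The lower bound holds for $d\geq100k^2$ and comes from the construction of Karthik and Manurangsi. Hence the answer to the question about graphs is negative: positive density forces polynomial contact dimension. Moreover, $\log(1/p(d^k,d))=k^{1+o(1)}$ in the stated range. A factor $\log^2k$ between the two exponents remains, and I do not close it.

The proof has three steps. The first rescales the matrix so that its rows become vectors with mean nearly zero and pairwise inner products at most one. The second shows that frequent contacts produce \emph{cells}, which are large sets of vectors that have nearly the same inner product with almost every third vector. The third partitions the vectors into cells and shows that nearly all contacts join cells with nearly equal centers. This yields a sparse cut, which an extremal choice of the point set has ruled out.

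\paragraph{Related Literature.}
Most work on the minimum distance problem fixes the dimension. Harborth (1974) solved the planar case, Strachan (2026) is a recent contribution in dimension three, and Bezdek and Khan (2018) and Swanepoel (2018) survey the general bounds. Those bounds are expressed through kissing numbers and become trivial in the range studied here.

The contact dimension goes back to Pach (1980). Frankl and Maehara (1988) proved that it is linear in $n$ for $K_{n,n}$. It is also linear for random graphs (Reiterman, R\"odl and \v{S}i\v{n}ajov\'a, 1989; Bilu and Linial, 2005). David, Karthik and Laekhanukit (2018) connected it to the complexity of the closest pair problem. The closest earlier work is Karthik and Manurangsi (2020), whose construction this paper shows to be optimal up to the gap in \eqref{eq:main}.

Several tools are borrowed. Representations by vectors with inner products at most one are the Gram labelings of Kotlov, Lov\'asz and Vempala (1997). The first step uses matrix scaling (Sinkhorn, 1964), in the role that conformal centering plays in the separator theorem of Miller, Teng, Thurston and Vavasis (1997). The moment inequalities rest on the tensor argument of Welch (1974) and Sidelnikov (1974). The second step is a form of dependent random choice (Fox and Sudakov, 2011), and its conclusion resembles the representation of Dovbysh and Sudakov (1982) for infinite exchangeable Gram arrays. Removing dense caps one at a time and recentering them appears in Andoni and Razenshteyn (2015). Comparing two objects through their inner products with third objects underlies the similarity distance of Lov\'asz and Szegedy (2010), as well as the procedures of Zhang, Levina and Zhu (2017) and Mugnier (2022). The extremal choice of a subgraph follows Erd\H{o}s and Simonovits (1970). The ingredient that I believe to be new is Lemma~\ref{lem:cell}, together with the iteration that proves it.

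\medskip
Section~\ref{sec:steps} describes the three steps. Section~\ref{sec:results} states the bounds, Section~\ref{sec:app} applies them to the contact dimension, and Section~\ref{sec:conc} lists what remains open. The proofs are collected in the Appendix.

\paragraph{Notation.}
Logarithms are natural, $\norm{\cdot}$ is the Euclidean norm, and $t_+\equiv\max(t,0)$. The uniform distribution on a finite set $A$ is $\mu_A$. For distributions on a finite set, $\nu\leq C\nu'$ is meant pointwise, and $\nu(f)\equiv\sum_u\nu(u)f(u)$. A primed random variable is an independent copy of the unprimed one. Throughout, $d\geq2$ is an integer, $q$ is a large even integer, and $\eta\equiv10^{-8}$.

\section{Three-step argument}\label{sec:steps}

The argument uses only the following properties of \eqref{eq:model}.

\begin{hyp}\label{as:M}
$M$ is a real symmetric $n\times n$ matrix such that:
\begin{enumerate}[label=(\alph*)]
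\item $M_{ii}<0$ for all $i$, and $M_{ij}\geq0$ for all $i\neq j$.
\item $M$ has at most one positive eigenvalue, counted with multiplicity.
\item $M$ has rank at most $d$.
\end{enumerate}
\end{hyp}

A contact of $M$ is an ordered pair $(i,j)$ with $M_{ij}=0$, and $p(M)$ denotes the number of contacts divided by $n^2$. Assumption~\ref{as:M} passes to principal submatrices. It is also preserved, along with the contacts, when $M_{ij}$ is replaced by $w_iw_jM_{ij}$ with all $w_i>0$.

Consider balls in $\R^d$ with disjoint interiors, centers $x_i$, and radii $r_i>0$. With $h_i\equiv\norm{x_i}^2-r_i^2$,
\begin{align}
M_{ij}&\equiv\norm{x_i-x_j}^2-(r_i+r_j)^2\notag\\
&=\tfrac12(h_i+1)(h_j+1)-\tfrac12(h_i-1)(h_j-1)-2\ip{x_i}{x_j}-2r_ir_j.\label{eq:balls}
\end{align}
This matrix is a positive semidefinite matrix of rank one minus a positive semidefinite matrix of rank at most $d+2$. It therefore satisfies Assumption~\ref{as:M} with $d+3$ in place of $d$, and its contacts are the touching pairs. Equation~\eqref{eq:model} is the case $r_i=1/2$.

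\subsection{Preliminary normalization of the matrix}

Call a finite set $U\subset\R^d$ a \emph{configuration} if
\[
1<\norm{u}^2\leq4d\quad\text{for all }u\in U,\qquad \ip uv\leq1\quad\text{for all distinct }u,v\in U.
\]
A pair $(u,v)$ is a contact of $U$ if $\ip uv=1$. The first step turns nearly all of the matrix into a nearly centered configuration.

\begin{lem}[Normalization]\label{lem:norm}
Let Assumption~\ref{as:M} hold with $n\geq10^6d^2$. There are a set $I\subset\{1,\ldots,n\}$ with $|I|\geq n-20d\sqrt n$ and distinct vectors $(u_i)_{i\in I}$ forming a configuration, such that $\ip{u_i}{u_j}=1$ if and only if $M_{ij}=0$, and
\[
\Big\Vert\frac1{|I|}\sum_{i\in I}u_i\Big\Vert^2\leq\frac{55\,d}{\sqrt n}.
\]
\end{lem}

\subsection{Cells and comparisons with third points}

A subset $A$ of a configuration is a \emph{cell with center} $a\in\R^d$ if
\[
\big|\norm a^2-1\big|\leq\eta\qquad\text{and}\qquad\ip au\geq1-\eta\quad\text{for all }u\in A.
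\]
The second step finds a cell inside any large set that has many contacts.

\begin{lem}[Existence of Cells]\label{lem:cell}
There are absolute constants $\kappa\in(0,10^{-3}]$ and $q_0$ with the following property. Let $q\geq q_0$ be even, let $U\subset\R^d$ be a configuration, and let $T\subset U$ satisfy $|T|\geq d^{50q}$. If at least a fraction $\exp(-\kappa q/\log q)$ of the pairs in $U\times T$ are contacts, then $T$ contains a cell of size at least $e^{-q}|T|$.
\end{lem}

The idea is as follows. In a configuration with more than $d^{40q}$ points, the diagonal is too rare to affect moments of order $q$. Those moments then behave as if every vector had norm at most one. Suppose contacts have probability $e^{-L}$, and draw points $z,x_1,\ldots,x_m$ at random. With probability at least $e^{-mL}$, all the pairs $(z,x_i)$ are contacts, so the average $\bar x$ of the $x_i$ satisfies $\ip z{\bar x}=1$. If $mL$ is much smaller than $q$, the Cauchy--Schwarz inequality for $q$th tensor powers shows that two independent averages satisfy $\ip{\bar x}{\bar y}\approx1$ with probability about $e^{-2mL}$. This event requires $m^2$ approximate contacts, so each of them costs only about $2L/m$. After conditioning on the other points, approximate contacts have become much more likely.

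Each repetition of this argument squares the admissible value of $m$ and doubles the approximation error. After about $\log_2\log_2q$ repetitions, nearly all pairs are approximate contacts, and the mean of the resulting distribution is the center of a cell.

\subsection{Clustering along contacts}

A vector $u$ in a cell may be far from the center $a$, since $\norm u^2$ can be as large as $4d$. Yet $\ip{u-a}v$ is small for almost every third vector $v$. Contacts can thus be read off the centers.

\begin{lem}[Contacts Between Cells]\label{lem:between}
Let $q\geq4$ be even. Let $A$ and $B$ be cells of a configuration in $\R^d$, with centers $a$ and $b$ and with at least $d^{40q}$ points each.
\begin{enumerate}[label=(\alph*)]
\item The mean of $A$ is within distance $\sqrt{6\eta}$ of $a$.
\item If $\norm{a-b}>0.06$, then at most $6e^{-q}|A||B|$ pairs in $A\times B$ are contacts.
\end{enumerate}
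\end{lem}

Partition a centered configuration into cells and map each point to the center of its cell. The centers have norm close to one and mean close to zero, so two random points have distant images. By Lemma~\ref{lem:between}, the two ends of a typical contact have close images. The next lemma passes to a submatrix for which no such map exists.

\begin{lem}[Extremal Submatrix]\label{lem:expand}
Let Assumption~\ref{as:M} hold and let $p\equiv p(M)>0$. There is an index set $S$ of size $N\geq p^2n$ such that:
\begin{enumerate}[label=(\alph*)]
\item $S\times S$ contains at least $pN^2$ contacts, and every $i\in S$ is in contact with at least $pN/4$ indices of $S$.
\item For every $f:S\to\R^d$, the average of $\norm{f(i)-f(j)}$ over the contacts in $S\times S$ is at least half of its average over all of $S\times S$.
\end{enumerate}
\end{lem}

\noindent{\scshape Remark 1 (Role of the Dimension):} The rank serves only to discard a few indices and to bound the norms in Lemma~\ref{lem:norm}. No volume argument is used, and the constants do not depend on $d$. This is why the bounds below are informative even when $k$ is a constant and $d=n^{1/k}$.

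\medskip
\noindent{\scshape Remark 2 (The Logarithmic Loss):} The error in the proof of Lemma~\ref{lem:cell} doubles about $\log_2\log_2q$ times, so it must start at order $1/\log q$. This is the only source of the factor $\log k$ in the upper bound.

\section{High-dimensional bounds}\label{sec:results}

\subsection{Upper bound on the density of contacts}

\begin{thm}[Density of Contacts]\label{thm:main}
There are absolute constants $c>0$ and $k_0$ such that the following holds. If $M$ satisfies Assumption~\ref{as:M} and $n\geq d^k$ for a real number $k\geq k_0$, then
\[
p(M)\leq\exp(-ck/\log k).
\]
\end{thm}

None of the requirements on the signs can simply be dropped. The zero matrix shows that some condition on the diagonal is needed. The negative of the Gram matrix of many copies of two orthogonal unit vectors satisfies everything except the off-diagonal condition, and half of its entries vanish.

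Since $d+3\leq d^3$, Theorem~\ref{thm:main} applies to \eqref{eq:balls} with $k/3$ in place of $k$. This gives the following, after a change of constants.

\begin{cor}[Ball Packings]\label{cor:balls}
There are absolute constants $c>0$ and $k_0$ such that, if $k\geq k_0$ and $n\geq d^k$, every packing of $n$ balls of arbitrary radii in $\R^d$ has at most $\exp(-ck/\log k)\,n^2$ touching pairs. In particular, $p(n,d)\leq\exp(-ck/\log k)$.
\end{cor}

\subsection{A nearly matching construction}

The next proposition restates the Reed--Solomon construction of Karthik and Manurangsi (2020) in the present parameters. Its short proof is included for completeness.

\begin{prop}[Reed--Solomon Point Sets]\label{prop:RS}~
\begin{enumerate}[label=(\alph*)]
\item For every prime $Q$ and integer $2\leq h\leq Q$, there is a set of $Q^h$ points in $\{0,1\}^{Q^2}$ in which each point is at the minimum distance from at least $h^{-h}Q^h$ others.
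\item If $k\geq2$, $d\geq100k^2$, and $n=d^k$ is an integer, then $p(n,d)\geq\frac12(5k)^{-5k}$.
\end{enumerate}
\end{prop}

Corollary~\ref{cor:balls} and Proposition~\ref{prop:RS} together give \eqref{eq:main}. Thus
\[
p(d^k,d)=\exp\big(-k^{1+o(1)}\big)\qquad\text{as }k\to\infty,\text{ uniformly over }d\geq100k^2.
\]
The same formula holds whether the points are required to be binary vectors or are allowed to be the centers of balls of different radii.

\section{Application: contact dimension and closest pairs}\label{sec:app}

\begin{cor}[Contact Dimension of Dense Graphs]\label{cor:cd}
There are absolute constants $c,C>0$ such that the following holds. Let $0<p\leq1/4$ and $L\equiv2+\log(1/p)$.
\begin{enumerate}[label=(\alph*)]
\item Every graph $G$ with $n$ vertices and at least $pn^2/2$ edges satisfies
\[
\cd(G)\geq n^{c/(L\log L)}-3.
\]
\item For infinitely many $n$, some graph with $n$ vertices and at least $pn^2/2$ edges satisfies $\cd(G)\leq n^{C(\log L)/L}$.
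\end{enumerate}
\end{cor}

The least contact dimension at density $p$ is therefore $n^{\gamma}$ with $\gamma=(\log(1/p))^{-1+o(1)}$ as $p\to0$, where $n$ is large in terms of $p$.

This has a consequence for reductions from the bichromatic to the monochromatic Euclidean closest pair problem. The reduction of Karthik and Manurangsi (2020) appends to the input a realization of a bipartite contact graph of density $p$. It needs at least about $1/p$ calls, in order to cover every bichromatic pair by an edge. Corollary~\ref{cor:cd} bounds this overhead from below for every possible choice of the graph. A bounded number of calls requires $n^{\Omega(1)}$ additional dimensions. With polylogarithmically many additional dimensions, the number of calls is at least
\[
\exp\big(\Omega(\log n/(\log\log n)^2)\big).
\]
Hence no gadget of this kind transfers polylogarithmic savings in running time from one problem to the other in polylogarithmic dimension.

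\section{Conclusion}\label{sec:conc}

In a set of points that is much larger than its dimension, the minimum distance is rare. For $d^k$ points in dimension $d\geq100k^2$, its largest possible frequency is $\exp(-k^{1+o(1)})$, and every dense graph has polynomial contact dimension. The cause is that frequent contacts force the points to cluster, which contradicts the expansion of an extremal example.

Three questions are not answered here. Can the factor $1/\log k$ be removed from Theorem~\ref{thm:main}? Is there a construction with density $e^{-O(k)}$, or are Reed--Solomon codes optimal up to a constant in the exponent? And can $n^{2-\varepsilon}$ contacts occur in dimension $O_\varepsilon(\log n)$ for every $\varepsilon>0$? The bounds above allow this last possibility. It bears on the question of Williams (2018) whether Euclidean closest pair needs nearly quadratic time in every superlogarithmic dimension.

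\clearpage
\appendix
\begin{center}\Huge Appendix\end{center}

\section{Moment inequalities}

\begin{lem}\label{lem:moment}
Let $X$ and $Y$ be independent, finitely supported random vectors in a Euclidean space.
\begin{enumerate}[label=(\alph*)]
\item For every integer $j\geq1$, $\E\ip X{X'}^j\geq0$ and
\[
\big(\E\ip XY^j\big)^2\leq\E\ip X{X'}^j\ \E\ip Y{Y'}^j.
\]
\item Let $q$ be even and $\alpha,\rho>0$. Suppose that $\norm X^2\leq\rho$, that distinct points in the support of $X$ have inner product at most $\alpha$, and that every atom of $X$ has mass at most $(\alpha/\rho)^{q+1}$. Then $\E\ip X{X'}^q\leq4\alpha^q$.
\end{enumerate}
\end{lem}

\noindent{\bf Proof.} Part (a) follows from $\E\ip XY^j=\ip{\E X^{\otimes j}}{\E Y^{\otimes j}}$. For (b), let $Z\equiv\ip X{X'}$. Since $q+1$ is odd and $\E Z^{q+1}\geq0$,
\[
\E|Z|^{q+1}\leq2\,\E Z_+^{q+1}\leq2\big(\alpha^{q+1}+\rho^{q+1}\Pr(X=X')\big)\leq4\alpha^{q+1}.
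\]
Jensen's inequality gives the claim.\qed

Call a distribution on a configuration in $\R^d$ \emph{flat} if its atoms have mass at most $d^{-40q}$. Since $4d\leq d^3$, Lemma~\ref{lem:moment}(b) gives
\begin{equation}\label{eq:flat}
\E\ip u{u'}^q\leq4\qquad\text{whenever the law of $u$ is flat.}
\end{equation}

The next lemma is a weak form of a bound of Rankin (1955).

\begin{lem}\label{lem:long}
If $N$ vectors in $\R^d$ have squared norms greater than $4d$ and pairwise inner products at most one, then $N\leq4d$.
\end{lem}

\noindent{\bf Proof.} Let $X$ be uniform on the corresponding unit vectors and let $Z\equiv\ip X{X'}$. The matrix $\E XX^\top$ has trace one, so $\E Z^2=\mathrm{tr}[(\E XX^\top)^2]\geq1/d$. Using $|Z|\leq1$ and $\E Z\geq0$,
\[
\frac1d\leq\E|Z|\leq2\,\E Z_+\leq\frac1{2d}+\frac2N.
\]
Hence $N\leq4d$.\qed

\section{Extension to curves on a surface}

Let $C_1,\ldots,C_n$ be distinct irreducible curves of negative self-intersection on a smooth projective surface of Picard number at most $d$. The intersection matrix $(C_i\cdot C_j)$ satisfies Assumption~\ref{as:M}; part (b) is the Hodge index theorem. Its zero entries are the disjoint pairs. By Theorem~\ref{thm:main}, if $n\geq d^k$ and $k\geq k_0$, then at most $\exp(-ck/\log k)\,n^2$ pairs of these curves are disjoint.

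\section{Proofs of the results}

\subsection{Proof of Lemma~\ref{lem:norm}}

\noindent 1. \emph{Scaling the rows.} Choose $W>0$ such that $W^2M_{ij}>n$ for every positive entry of $M$. The function
\[
\frac1{2n}\sum_{i\neq j}M_{ij}w_iw_j-\sum_i\log w_i
\]
attains its minimum on $(0,W]^n$, because it tends to infinity when a coordinate tends to zero. At a minimizer, the numbers
\[
r_i\equiv\frac1n\sum_{j\neq i}w_iw_jM_{ij}
\]
satisfy $r_i\leq1$, with equality if $w_i<W$. If $w_i=w_j=W$ and $i\neq j$, then $r_i\leq1$ forces $M_{ij}=0$. The indices with $w_i=W$ thus form a nonsingular diagonal submatrix, so there are at most $d$ of them. Replace $M_{ij}$ by $w_iw_jM_{ij}$. Every off-diagonal row sum is now at most $n$, and all but $d$ of them equal $n$.

\medskip
\noindent 2. \emph{Large diagonal entries.} Let $H\equiv\{i:|M_{ii}|>\sqrt n\}$. I claim that $|H|\leq4d\sqrt n$. Otherwise, draw a uniform subset of $H$ of size $2d$. The expected sum of the off-diagonal entries of the corresponding principal submatrix is at most
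\[
(2d/|H|)^2\,|H|\,n<d\sqrt n.
\]
In some such submatrix, fewer than $d$ rows have off-diagonal sum at least $\sqrt n$. The other rows index a strictly diagonally dominant principal submatrix of order at least $d+1$. This contradicts the rank bound.

\medskip
\noindent 3. \emph{Choosing a direction.} Write $M_{ij}=[\xi_i,\xi_j]$, where $[\cdot,\cdot]$ is a nondegenerate symmetric bilinear form with at most one positive direction, on a space of dimension at most $d$. Put $\tau\equiv n^{-1}\sum_{j\notin H}\xi_j$. For $i\notin H$,
\[
t_i\equiv[\xi_i,\tau]=r_i+\frac{M_{ii}}n-\frac1n\sum_{j\in H}M_{ij}\leq1.
\]
Summing over $i$ and using the symmetry of $M$ gives
\begin{equation}\label{eq:deficit}
\sum_{i\notin H}(1-t_i)\leq d+\sqrt n+|H|\leq6d\sqrt n.
\end{equation}
Let $\epsilon\equiv d/\sqrt n\leq10^{-3}$. Then
\[
\sigma\equiv[\tau,\tau]=\frac1n\sum_{i\notin H}t_i\geq1-10\epsilon>0.
\]
Consequently, $-[\cdot,\cdot]$ is a Euclidean inner product on the orthogonal complement of $\tau$. Identify that complement with a subspace of $\R^d$.

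By \eqref{eq:deficit}, at most $12d\sqrt n$ indices outside $H$ have $t_i<1/2$. For the others, let $u_i$ be the projection of $\sqrt\sigma\,\xi_i/t_i$ onto the complement of $\tau$. Then
\begin{equation}\label{eq:gram}
\ip{u_i}{u_j}=1-\frac{\sigma M_{ij}}{t_it_j}.
\end{equation}
Hence $\norm{u_i}^2>1\geq\ip{u_i}{u_j}$ for $i\neq j$. The vectors are therefore distinct, and they have the same contacts as $M$. By Lemma~\ref{lem:long}, at most $4d$ of them have $\norm{u_i}^2>4d$. Discard these and let $I$ index the rest. At most $20d\sqrt n$ indices have been lost in total.

\medskip
\noindent 4. \emph{The mean.} For $i\in I$, we have $1/2\leq t_i\leq1$ and $|M_{ii}|\leq\sqrt n$. Each lost index removes at most $2n$ from the sum of the off-diagonal entries. Thus
\[
\sum_{i,j\in I}\frac{M_{ij}}{t_it_j}\geq n(n-d)-40\,dn\sqrt n-4n\sqrt n\geq(1-45\epsilon)n^2.
\]
Averaging \eqref{eq:gram} over $I\times I$ shows that the squared norm of the mean is at most $1-(1-10\epsilon)(1-45\epsilon)\leq55\epsilon$.\qed

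\subsection{Proof of Lemma~\ref{lem:cell}}

For $u,v\in\R^d$, define
\[
K(u,v)\equiv\frac{1+\ip uv}2,\qquad s(u,v)\equiv\big(1-K(u,v)\big)_+.
\]
The kernel $K$ is the inner product of $(1,u)/\sqrt2$ and $(1,v)/\sqrt2$, so Lemma~\ref{lem:moment}(a) applies to it. It is affine in each argument. By \eqref{eq:flat} and convexity,
\begin{equation}\label{eq:Kflat}
\E K(u,u')^q\leq4\qquad\text{whenever the law of $u$ is flat.}
\end{equation}
We always have $K\geq1-s$, with equality at distinct points of $U$. At a contact, $s=0$.

Say that a pair $(\nu_1,\nu_2)$ of distributions on $U$ is \emph{$(\delta,m)$-rich} if
\[
\E_{\nu_1\otimes\nu_2}\,e^{-(q/m)s}\geq e^{-\delta q/m}.
\]
The following lemma carries out one repetition of the argument sketched in Section~\ref{sec:steps}.

\begin{lem}\label{lem:step}
Let $0<\delta\leq1/10$ and $\delta^2q\geq9$, and let $2\leq m\leq q$ be an integer. If $\nu_1$ and $\nu_2$ are flat and $(\nu_1,\nu_2)$ is $(\delta,m)$-rich, then there is a $(2\delta+10\delta^2,m^2)$-rich pair $(\widetilde\nu_1,\widetilde\nu_2)$ with $\widetilde\nu_1,\widetilde\nu_2\leq e^{6\delta q}\nu_2$.
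\end{lem}

\noindent{\bf Proof of Lemma~\ref{lem:step}.} The hypotheses imply $q\geq900$ and $\delta q\geq3\sqrt q$. Draw $z\sim\nu_1$ and $x_1,\ldots,x_m,y_1,\ldots,y_m\sim\nu_2$, all independent. Let $\bar x$ and $\bar y$ be the averages of the $x_i$ and of the $y_j$.

\medskip
\noindent 1. \emph{Stars.} Let $\bar s\equiv m^{-1}\sum_is(z,x_i)$. Conditioning on $z$ and applying Jensen's inequality gives
\[
\E e^{-q\bar s}=\E_z\Big[\big(\E_xe^{-(q/m)s(z,x)}\big)^m\Big]\geq e^{-\delta q}.
\]
The event $\{\bar s>2\delta\}$ contributes at most $e^{-2\delta q}$ to this expectation. On its complement,
\[
K(z,\bar x)\geq1-\bar s\geq e^{-\bar s-\bar s^2}\geq e^{-\bar s-4\delta^2}.
\]
Since $q$ is even, it follows that
\[
\E K(z,\bar x)^q\geq e^{-4\delta^2q}\big(e^{-\delta q}-e^{-2\delta q}\big)\geq\tfrac12e^{-(\delta+4\delta^2)q}.
\]
Lemma~\ref{lem:moment}(a) and \eqref{eq:Kflat}, the latter applied to $z$, now yield
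\begin{equation}\label{eq:CS}
\E K(\bar x,\bar y)^q\geq\tfrac1{16}e^{-(2\delta+8\delta^2)q}.
\end{equation}

\noindent 2. \emph{Complete bipartite graphs.} Let $\lambda\equiv q/m^2$ and
\[
F\equiv\prod_{i,j=1}^me^{-\lambda s(x_i,y_j)}.
\]
Split the left side of \eqref{eq:CS} into three parts.
\begin{itemize}
\item The event that $x_i=y_j$ for some $i,j$ has probability at most $m^2d^{-40q}$, and $|K(\bar x,\bar y)|\leq d^3$. Its contribution is at most $q^2d^{-37q}\leq2^{-q}$.
\item If $K(\bar x,\bar y)<0$, then $|K(\bar x,\bar y)|\leq\frac12m^{-2}\sum_{i,j}|\ip{x_i}{y_j}|$. By convexity and \eqref{eq:flat}, this event contributes at most $4\cdot2^{-q}$.
\item Outside these two events, $0\leq K(\bar x,\bar y)=1-m^{-2}\sum_{i,j}s(x_i,y_j)$, so $K(\bar x,\bar y)^q\leq F$.
\end{itemize}
Put $\beta\equiv2\delta+9\delta^2$. Using $2\delta+8\delta^2\leq0.28$, $q\geq900$, and $\delta^2q\geq9$, we obtain
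\begin{equation}\label{eq:F}
\E F\geq\tfrac1{16}e^{-(2\delta+8\delta^2)q}-5\cdot2^{-q}\geq\tfrac1{32}e^{-(2\delta+8\delta^2)q}\geq e^{-\beta q}.
\end{equation}

\noindent 3. \emph{Isolating one edge.} Order the $m^2$ factors of $F$, each of which lies in $(0,1]$. Let $F_\ell$ be the product of the first $\ell$ factors and let $Z_\ell\equiv\E F_\ell$. Then
\[
1=Z_0\geq Z_1\geq\cdots\geq Z_{m^2}\geq e^{-\beta q}\geq e^{-3\delta q}.
\]
Hence $Z_\ell/Z_{\ell-1}\geq e^{-\beta\lambda}$ for some $\ell$. Suppose that the $\ell$th factor involves $(x_i,y_j)$, and let $\omega$ collect the other $2m-2$ points. No factor of $F_{\ell-1}$ involves both $x_i$ and $y_j$, so
\[
F_{\ell-1}=f_\omega(x_i)\,g_\omega(y_j)\,h_\omega,
\]
where all three terms lie in $(0,1]$.

Let $\mathbb Q$ be the law with density $F_{\ell-1}/Z_{\ell-1}$ with respect to the original one. Under $\mathbb Q$ and given $\omega$, the points $x_i$ and $y_j$ are independent, with laws
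\[
\nu_1^\omega\equiv\frac{f_\omega\,\nu_2}{\nu_2(f_\omega)},\qquad\nu_2^\omega\equiv\frac{g_\omega\,\nu_2}{\nu_2(g_\omega)}.
\]
The variable $Y(\omega)\equiv\E_{\nu_1^\omega\otimes\nu_2^\omega}e^{-\lambda s}$ lies in $[0,1]$ and satisfies $\E_{\mathbb Q}Y=Z_\ell/Z_{\ell-1}\geq e^{-\beta\lambda}$. With $\widetilde\delta\equiv\beta+\delta^2=2\delta+10\delta^2$,
\[
\mathbb Q\big(Y\geq e^{-\widetilde\delta\lambda}\big)\geq e^{-\beta\lambda}-e^{-\widetilde\delta\lambda}\geq\delta^2\lambda\,e^{-\widetilde\delta\lambda}\geq q^{-2}e^{-\delta q}\geq e^{-2\delta q}.
\]
Here I used $\delta^2\lambda\geq9/m^2$, $\widetilde\delta\lambda\leq3\delta q/4$, and $q^2\leq e^{3\sqrt q}\leq e^{\delta q}$.

On the other hand, $F_{\ell-1}\leq f_\omega(x_i)$. Integrating over $x_i$ first gives
\[
\mathbb Q\big(\nu_2(f_\omega)<e^{-6\delta q}\big)\leq e^{-6\delta q}/Z_{\ell-1}\leq e^{-3\delta q},
\]
and the same bound holds for $g_\omega$. Since $2e^{-3\delta q}<e^{-2\delta q}$, there is an $\omega$ with $Y(\omega)\geq e^{-\widetilde\delta\lambda}$ and $\nu_2(f_\omega),\nu_2(g_\omega)\geq e^{-6\delta q}$. The pair $(\nu_1^\omega,\nu_2^\omega)$ has the required properties.\qed

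\noindent{\bf Completion of the proof of Lemma~\ref{lem:cell}.} The constant $\kappa\leq10^{-3}$ is fixed at the end, and $q_0$ is then taken large in terms of $\kappa$. Define
\[
\delta_0\equiv\frac{2\kappa}{\log q},\qquad\delta_{j+1}\equiv2\delta_j+10\delta_j^2,\qquad m_j\equiv2^{2^j}.
\]
Let $J\geq1$ be the first index with $m_J\geq q$. Then $m_J<q^2$, so $2^J\leq3\log q$. The recursion can be written as $1+10\delta_{j+1}=(1+10\delta_j)^2$. Therefore
\[
1+10\delta_J=(1+10\delta_0)^{2^J}\leq e^{60\kappa},\qquad\text{and}\qquad\sum_{j<J}\delta_j\leq\delta_J\leq7\kappa.
\]
Also, $\delta_0^2q\geq9$ once $q_0$ is large.

The hypothesis on contacts shows that $(\mu_U,\mu_T)$ is $(\delta_0,m_0)$-rich, and both distributions are flat. Apply Lemma~\ref{lem:step} $J$ times. Every distribution produced is at most
\[
\exp\Big(6q\sum_{j<J}\delta_j\Big)\mu_T\leq e^{q/2}\mu_T.
\]
It is thus flat, because $|T|\geq d^{50q}$, and each application is legitimate. The outcome is a $(\delta,m_J)$-rich pair $(\nu_1,\nu_2)$ with $\delta\equiv\delta_J\leq7\kappa$ and $\nu_1,\nu_2\leq e^{q/2}\mu_T$.

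Let $\lambda\equiv q/m_J\leq1$, and draw $(u,v)\sim\nu_1\otimes\nu_2$. Richness gives $\E[1-e^{-\lambda s}]\leq\delta\lambda$. Since $1-e^{-\lambda\sqrt\delta}\geq\lambda\sqrt\delta/2$, Markov's inequality yields $\Pr(s>\sqrt\delta)\leq2\sqrt\delta$. By Lemma~\ref{lem:moment}(a) and \eqref{eq:Kflat}, $\E K(u,v)^q\leq4$, so $(\E K^2)^{1/2}\leq2$. Hence
\[
\E K(u,v)\geq(1-\sqrt\delta)(1-2\sqrt\delta)-2(2\sqrt\delta)^{1/2}\geq1-6\delta^{1/4}.
\]
The means $a\equiv\E u$ and $b\equiv\E v$ therefore satisfy $\ip ab\geq1-12\delta^{1/4}$. By \eqref{eq:flat}, $\norm a^2=\E\ip u{u'}\leq4^{1/q}$, and likewise $\norm b^2\leq4^{1/q}$. It follows that
\[
\big|\norm a^2-1\big|=O(\kappa^{1/4}+1/q),
\]
with an absolute implied constant. Moreover, $\E\ip au=\norm a^2$, and Jensen's inequality gives $\E\ip au^2\leq\E\ip{u'}u^2\leq4^{2/q}$. Thus
\[
\E\big(\ip au-1\big)^2\leq4^{2/q}-2\norm a^2+1=O(\kappa^{1/4}+1/q).
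\]
Choose $\kappa$ small and $q_0$ large so that the two error terms are at most $\eta$ and $\eta^2/2$, respectively. Then $A\equiv\{u\in T:\ip au\geq1-\eta\}$ is a cell with center $a$, and $\nu_1(A)\geq1/2$. Finally, $|A|\geq\frac12e^{-q/2}|T|\geq e^{-q}|T|$.\qed

\subsection{Proof of Lemma~\ref{lem:between}}

For distinct $u,u'\in A$,
\[
\ip{u-a}{u'-a}\leq1-2(1-\eta)+(1+\eta)=3\eta.
\]
Also, $\norm{u-a}^2\leq16d$. Since $3\eta/(16d)\geq d^{-31}$ and $31(q+1)\leq40q$, Lemma~\ref{lem:moment}(b) applies to $u-a$ with $u\sim\mu_A$. It gives
\begin{equation}\label{eq:resid}
\E\ip{u-a}{u'-a}^q\leq4(3\eta)^q.
\end{equation}
The same holds for $B$. Part (a) follows from
\[
\norm{\E u-a}^2=\E\ip{u-a}{u'-a}\leq4^{1/q}\cdot3\eta\leq6\eta.
\]

For (b), draw $(u,v)\sim\mu_A\otimes\mu_B$. Lemma~\ref{lem:moment}(a), combined with \eqref{eq:flat} and \eqref{eq:resid}, gives
\[
\E\ip{u-a}v^q\leq4(3\eta)^{q/2},\qquad\E\ip a{v-b}^q\leq2\norm a^q(3\eta)^{q/2}\leq2(6\eta)^{q/2}.
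\]
If $\norm{a-b}>0.06$, then $1-\ip ab>0.0018-\eta>16\sqrt\eta$. At a contact,
\[
1-\ip ab=\ip{u-a}v+\ip a{v-b},
\]
so one of the two terms on the right exceeds $8\sqrt\eta$. By Markov's inequality, this has probability at most $6(\sqrt6/8)^q\leq6e^{-q}$.\qed

\subsection{Proof of Lemma~\ref{lem:expand}}

Let $z(S)$ be the number of contacts in $S\times S$. Choose a nonempty $S$ that maximizes $z(S)/|S|^{3/2}$, and let $N\equiv|S|$. Note that $N\geq2$, since $p>0$. Comparison with the full index set gives $z(S)\geq p\sqrt n\,N^{3/2}\geq pN^2$. Since $z(S)\leq N^2$, it also gives $N\geq p^2n$.

Split $S$ into two parts of sizes $tN$ and $(1-t)N$. By maximality and the inequality $\sqrt t\leq(1+t)/2$, the fraction of the contacts that lie within a part is at most
\[
t^{3/2}+(1-t)^{3/2}\leq1-t(1-t).
\]
So a fraction at least $t(1-t)$ of the contacts cross the split. Taking one part to be a single index shows that this index is in contact with at least $z(S)/(4N)\geq pN/4$ others. This proves (a).

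The fraction of all pairs in $S\times S$ that cross the split is $2t(1-t)$. Hence (b) holds when $f$ is the indicator of a subset. It extends to real-valued $f$ by integrating over level sets. It then extends to vector-valued $f$, because $\norm w$ is a constant multiple of $\E|\ip gw|$ for a standard Gaussian vector $g$.\qed

\subsection{Proof of Theorem~\ref{thm:main}}

Let $q$ be the largest even integer not exceeding $k/60$. Take $k_0$ so large that $q\geq q_0$, $q\geq k/70$, and the inequalities below hold. They are all uniform in $d\geq2$. Suppose that
\begin{equation}\label{eq:contra}
p\equiv p(M)\geq\exp\Big(-\frac{\kappa q}{2\log q}\Big).
\end{equation}
It suffices to derive a contradiction, since the theorem then holds with $c=\kappa/140$. Note that $p\geq e^{-q/4}$ and $\eta p\geq6e^{-q}$.

\medskip
\noindent 1. \emph{Normalization.} Take $S$ from Lemma~\ref{lem:expand}. Its size satisfies $N\geq p^2n\geq d^{59q}$. Apply Lemma~\ref{lem:norm} to the principal submatrix indexed by $S$, and identify the surviving indices with the resulting configuration $U$. Then
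\[
|S\setminus U|\leq20d\sqrt N\leq\eta pN,
\]
and the mean of $U$ has norm at most $10^{-3}$. By Lemma~\ref{lem:expand}(a), every point of $U$ is in contact with at least $pN/8$ points of $U$.

\medskip
\noindent 2. \emph{Partition into cells.} Start with $T=U$. As long as $|T|\geq\eta pN$, we have $|T|\geq d^{50q}$. The fraction of contacts in $U\times T$ is at least $p/8$, which is at least $\exp(-\kappa q/\log q)$ by \eqref{eq:contra}. Lemma~\ref{lem:cell} therefore provides a cell in $T$ of size at least $e^{-q}d^{50q}\geq d^{40q}$. Remove it from $T$ and repeat.

The process ends with disjoint cells and a leftover set $T$ of size less than $\eta pN$. Let $Z\equiv T\cup(S\setminus U)$, so that $|Z|\leq2\eta pN$. Define $f:S\to\R^d$ by sending each point of a cell to the center of that cell, and each point of $Z$ to $0$. Then $\norm{f(i)}^2\leq1+\eta$ for all $i$.

\medskip
\noindent 3. \emph{Contacts have close images.} At most $2|Z|N\leq4\eta pN^2$ contacts involve $Z$. By Lemma~\ref{lem:between}(b), at most $6e^{-q}N^2\leq\eta pN^2$ contacts join cells whose centers are more than $0.06$ apart. Since $S\times S$ contains at least $pN^2$ contacts, the average of $\norm{f(i)-f(j)}$ over them is at most
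\begin{equation}\label{eq:close}
0.06+5\eta\cdot2\sqrt{1+\eta}<0.07.
\end{equation}

\noindent 4. \emph{Random pairs have distant images.} Let $i$ be uniform on $S$. Because $T$ is part of a configuration,
\[
\Big\Vert\sum_{u\in T}u\Big\Vert^2\leq|T|^2+4d|T|\leq(10^{-3}N)^2.
\]
Combining this with Lemma~\ref{lem:between}(a) and the bound on the mean of $U$ gives
\[
\norm{\E f(i)}\leq\sqrt{6\eta}+2\cdot10^{-3}<0.01.
\]
Also, $\E\norm{f(i)}^2\geq(1-\eta)(1-2\eta)$. Therefore
\begin{equation}\label{eq:far}
\E\norm{f(i)-f(i')}\geq\frac{\E\norm{f(i)-f(i')}^2}{2\sqrt{1+\eta}}=\frac{\E\norm{f(i)}^2-\norm{\E f(i)}^2}{\sqrt{1+\eta}}>0.9.
\end{equation}
Inequalities \eqref{eq:close} and \eqref{eq:far} contradict Lemma~\ref{lem:expand}(b).\qed

\subsection{Proof of Proposition~\ref{prop:RS}}

(a) Map each polynomial of degree less than $h$ over $\mathbb F_Q$ to the indicator vector of its graph in $\mathbb F_Q^2$. Two distinct polynomials that agree at $j$ points have images at squared distance $2(Q-j)$. We have $j\leq h-1$, with equality exactly when the difference is a nonzero multiple of a product of $h-1$ distinct monic linear factors. The number of nearest neighbors of each point is therefore
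\[
(Q-1)\binom Q{h-1}\geq\frac Q2\Big(\frac Q{h-1}\Big)^{h-1}\geq h^{-h}Q^h.
\]

(b) By Bertrand's postulate, there is a prime $Q$ between $\sqrt d/2$ and $\sqrt d$. Then $Q\geq d^{1/4}$ and $Q\geq5k$. With $h\equiv\lceil4k\rceil\leq5k$, the set from (a) lies in $\R^d$ and has at least $n$ points. By averaging, it has a subset of size $n$ in which at least $h^{-h}n(n-1)$ ordered pairs are at the original minimum distance. This distance is then also the minimum distance of the subset.\qed

\subsection{Proof of Corollary~\ref{cor:cd}}

(a) A realization of $G$ in dimension $d=\cd(G)$ gives, through \eqref{eq:balls}, a matrix that satisfies Assumption~\ref{as:M} with rank at most $d+3$ and has $p(M)\geq p$. Let $k\equiv\log n/\log(d+3)$. By Theorem~\ref{thm:main}, either $k<k_0$ or $ck/\log k\leq\log(1/p)$. In both cases $k=O(L\log L)$, and $d+3=n^{1/k}$.

(b) Let $h$ be the largest integer with $h^{-h}\geq p$. Then $h\geq2$ and $h=\Omega(L/\log L)$. For each prime $Q\geq h$, the minimum distance graph from Proposition~\ref{prop:RS}(a) has $n=Q^h$ vertices, at least $pn^2/2$ edges, and contact dimension at most $Q^2=n^{2/h}$.\qed

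\section*{References}
{\small
\begin{description}[itemsep=1pt,font=\normalfont]
\item Andoni, A. and I. Razenshteyn (2015). Optimal data-dependent hashing for approximate near neighbors. \emph{Proceedings of STOC}.
\item Bezdek, K. and M. A. Khan (2018). Contact numbers for sphere packings. In \emph{New Trends in Intuitive Geometry}. arXiv:1601.00145.
\item Bilu, Y. and N. Linial (2005). Monotone maps, sphericity and bounded second eigenvalue. \emph{Journal of Combinatorial Theory, Series B} 95.
\item David, R., Karthik C. S., and B. Laekhanukit (2018). On the complexity of closest pair via polar-pair of point-sets. \emph{Proceedings of SoCG}.
\item Dovbysh, L. N. and V. N. Sudakov (1982). Gram--de Finetti matrices. \emph{Zapiski Nauchnykh Seminarov LOMI} 119.
\item Erd\H{o}s, P. (1946). On sets of distances of $n$ points. \emph{American Mathematical Monthly} 53.
\item Erd\H{o}s, P. and M. Simonovits (1970). Some extremal problems in graph theory. In \emph{Combinatorial Theory and Its Applications}.
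\item Fox, J. and B. Sudakov (2011). Dependent random choice. \emph{Random Structures and Algorithms} 38.
\item Frankl, P. and H. Maehara (1988). On the contact dimensions of graphs. \emph{Discrete and Computational Geometry} 3.
\item Harborth, H. (1974). L\"osung zu Problem 664A. \emph{Elemente der Mathematik} 29.
\item Karthik C. S. and P. Manurangsi (2020). On closest pair in Euclidean metric: Monochromatic is as hard as bichromatic. \emph{Combinatorica} 40. arXiv:1812.00901.
\item Kotlov, A., L. Lov\'asz, and S. Vempala (1997). The Colin de Verdi\`ere number and sphere representations of a graph. \emph{Combinatorica} 17.
\item Lov\'asz, L. and B. Szegedy (2010). Regularity partitions and the topology of graphons. In \emph{An Irregular Mind}.
\item Miller, G. L., S.-H. Teng, W. Thurston, and S. A. Vavasis (1997). Separators for sphere-packings and nearest neighbor graphs. \emph{Journal of the ACM} 44.
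\item Mugnier, M. (2022). A simple and computationally trivial estimator for grouped fixed effects models. arXiv preprint.
\item Pach, J. (1980). Decomposition of multiple packing and covering. \emph{2. Kolloquium \"uber Diskrete Geometrie}, Salzburg.
\item Rankin, R. A. (1955). The closest packing of spherical caps in $n$ dimensions. \emph{Proceedings of the Glasgow Mathematical Association} 2.
\item Reiterman, J., V. R\"odl, and E. \v{S}i\v{n}ajov\'a (1989). Embeddings of graphs in Euclidean spaces. \emph{Discrete and Computational Geometry} 4.
\item Sidelnikov, V. M. (1974). New bounds for densest packing of spheres in $n$-dimensional Euclidean space. \emph{Mathematics of the USSR-Sbornik} 24.
\item Sinkhorn, R. (1964). A relationship between arbitrary positive matrices and doubly stochastic matrices. \emph{Annals of Mathematical Statistics} 35.
\item Strachan, C. (2026). The number of touching pairs of congruent sphere packings in Euclidean 3-space. arXiv:2609.31331.
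\item Swanepoel, K. J. (2018). Combinatorial distance geometry in normed spaces. In \emph{New Trends in Intuitive Geometry}. arXiv:1702.00066.
\item Welch, L. R. (1974). Lower bounds on the maximum cross correlation of signals. \emph{IEEE Transactions on Information Theory} 20.
\item Williams, R. (2018). On the difference between closest, furthest, and orthogonal pairs: Nearly-linear vs barely-subquadratic complexity. \emph{Proceedings of SODA}. arXiv:1709.05282.
\item Zhang, Y., E. Levina, and J. Zhu (2017). Estimating network edge probabilities by neighbourhood smoothing. \emph{Biometrika} 104.
\end{description}}

\end{document}
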